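\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\He}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dG}{\mathrm{d}\Gamma}

\begin{document}

\title[Ferromagnetism for Schr\"odinger operators]{Saturated ferromagnetism for many-electron Schr\"odinger operators with periodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

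\begin{abstract}
We prove that electrons in dimension $d\ge2$ which repel each other through a screened Coulomb potential have a fully polarized ground state in a suitable periodic array of identical wells. This holds at a fixed positive density, for arbitrarily large samples and for any strength of the repulsion. The Hamiltonian is the continuum Schr\"odinger operator, with no lattice approximation and no spin-dependent term. Its low excitation energies agree with those of a Heisenberg ferromagnet up to an arbitrarily small relative error, uniformly in the volume. The proof constructs a local, spin-invariant equivalence between its ground state projection and that of a model operator.
\end{abstract}
\maketitle

\section*{Introduction}

Let $V$ be a smooth real function on $\R^d$, periodic with respect to a lattice $\mathcal L$, and let $\T_L=\R^d/L\mathcal L$ for an integer $L\ge3$. Let $w$ be an even measurable function on $\R^d$, not almost everywhere zero, such that
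\begin{equation}\label{e:w}
0\le w(u)\le C|u|^{-1}e^{-2\kappa|u|}
\end{equation}
for some $C,\kappa>0$. The main example is the screened Coulomb potential. Denote by $w_L$ the sum of the translates of $w$ by $L\mathcal L$. A system of $N$ electrons is described by the operator
\begin{equation}\label{e:H}
H_{L,N}=\sum_{i=1}^N\bigl(-\Delta_i+V(u_i)\bigr)+\sum_{i<j}w_L(u_i-u_j)
\end{equation}
in $\bigwedge^N(L^2(\T_L)\otimes\C^2)$, defined by its quadratic form. It does not act on the spins, so it commutes with the total spin $S$, whose largest value is $N/2$.

Heisenberg \cite{He} proposed that ferromagnetism comes from repulsion and the Pauli principle alone, through an effective exchange interaction between spins. To verify such a picture in a realistic quantum system is one of the problems in Simon's list \cite{Si}. We solve the ground state form of this problem for screened interactions.

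\begin{mainthm}[Saturated ferromagnetism]\label{m1}
Let $d\ge2$ and let $w$ be as above. There exist a smooth periodic potential $V$ and an integer $n\ge1$ such that, for every $L\ge3$ and $N=nL^d$, the ground states of $H_{L,N}$ have total spin $N/2$ and form a single multiplet.
\end{mainthm}

On an interval this cannot happen, by the theorem of Lieb and Mattis \cite{LM}.

The crystal is explicit. Let $v\le0$ be any radial function in $C_c^\infty(\R^d)$ for which $-\Delta+v$ has its lowest eigenvalue in $[-\kappa^2,0)$. Such functions exist by scaling. After decreasing $\kappa$ and changing the unit of length, we assume that this eigenvalue is $-\kappa^2=-1$. Let $Q$ be the box $\{0,1,2,3\}^d$ without its $2^{d-1}$ top corners, those with last coordinate $3$, and put
\[
\Gamma=\{3m: m\in\Z^d,\ m_1\equiv\dots\equiv m_d \bmod 2\},\qquad n=|Q|-1 .
\]
Given $\ell,s>0$, we place atoms at the points
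\begin{equation}\label{e:crystal}
a=\ell(q+x)+sx/3,\quad q\in Q,\ x\in\Gamma,\qquad\text{and set}\quad V=\sum_a v(\cdot-a).
\end{equation}
Thus $\mathcal L=(\ell+s/3)\Gamma$. The atoms with a given $x$ form a \emph{cell}. For $d=3$ there are $60$ atoms and $59$ electrons per cell.

The cells of $\T_L$ form the graph $\Lambda=\Gamma/L\Gamma$, in which $x\sim y$ if $x-y\in\{\pm3\}^d$. The Heisenberg ferromagnet of spin $n/2$ on $\Lambda$ is
\begin{equation}\label{e:heis}
\He=\sum_{x\sim y}\He_{xy},\qquad \He_{xy}=\frac{n^2}4-\mathbf S_x\cdot\mathbf S_y ,
\end{equation}
each bond being counted once. It is nonnegative, and its kernel is the multiplet of maximal spin. Hence Theorem~\ref{m1} is contained in the next result.

\begin{mainthm}[Heisenberg spectrum and charge gap]\label{m2}
Let $d\ge2$ and $0<\delta\le1/2$. Let $V$ be given by \eqref{e:crystal}, with $s\ge s_0(\delta)$ and $\ell\ge\ell_0(s)$. There are $I,\lambda>0$ and $\mu\in\R$ such that the following holds for all $L\ge3$. Put $N_L=nL^d$, and let $\E$ be the lowest eigenvalue of $H_{L,N_L}$.
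\begin{enumerate}
\item Fix a value of the total spin. Let $\E_1\le\E_2\le\dots$ and $\eta_1\le\eta_2\le\dots$ be the eigenvalues of $H_{L,N_L}$ and of $\He$ with this spin, the second list being continued by $+\infty$. Then
\begin{align*}
\E_j-\E&\ge(1-\delta)I\min(\eta_j,\delta^{-1})&&\text{for all } j,\\
\E_j-\E&\le(1+\delta)I\eta_j&&\text{if }\eta_j\le\delta^{-1}.
\end{align*}
\item If $N\ne N_L$, then $H_{L,N}\ge\E+\mu(N-N_L)+\lambda/2$.
\end{enumerate}
\end{mainthm}

The error in (1) is relative. It therefore controls the long spin waves, whose energies are of order $L^{-2}$.

The mechanism is as follows. When the atoms are far apart, the repulsion is much larger than the tunneling amplitude, so double occupancy is suppressed. Each cell then contains one hole, whose motion aligns the spins of the cell, as found by Nagaoka \cite{Na} and Thouless \cite{Th}. Every missing corner is filled by an atom of a neighboring cell. A hole can enter this atom along one bond and return along another, and this aligns the two cells.

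As far as we know, earlier proofs of ferromagnetic order for itinerant electrons, valid in arbitrarily large volume at a fixed density and without magnetic field, concern lattice models. Lieb \cite{Li} obtained ferrimagnetism on bipartite lattices. Mielke \cite{Mi} and Tasaki \cite{Ta2} obtained saturated ferromagnetism in Hubbard models with a flat band. The closest results to ours are those of Tasaki \cite{Ta4} on dispersive bands and of Tanaka and Tasaki \cite{TT} on a metallic model. They use the special form of the hopping, and the fact that a Hubbard interaction vanishes on polarized states. For general small changes of the hopping, \cite{Ta3} proves stability against one spin flip. A tight-binding approximation does not transfer these results to \eqref{e:H}, because its error grows like $L^d$ while the gap above the ground state is $O(L^{-2})$. Moreover, polarized electrons do interact in \eqref{e:H}.

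Our starting point is the method of Kordyukov, Mathai and Shubin \cite{KMS}. They compare a periodic one-electron operator with a model operator made of isolated atoms. They compress a cut-off map between the two spectral projections and take its polar part. The result is an exact equivalence of projections which is local and respects the symmetry, so that invariants can be computed in the model. Their invariant is a class in $K$-theory, and ours is the total spin. We use their construction in Section~\ref{s:one}, with the usual tunneling estimates (cf.\ \cite{HS,Ca}), to write \eqref{e:H} exactly as part of a lattice system with infinite-dimensional sites.

For the many-electron projections one polar decomposition is not enough, since their overlap is expected to be exponentially small in the volume. In Section~\ref{s:abs} we build the equivalence as an infinite product of local rotations. The iteration is modelled on that of Bravyi, Hastings and Michalakis \cite{BHM}, and its first step is the perturbation theory of \cite{DFFR}. Unbounded perturbations of gapped systems were treated in \cite{Ya,DFPR}. Our system has no uniform gap. We compensate for this by making every rotation commute with the spin, which forces every error term to vanish on locally aligned states.

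We do not treat positive temperature or the unscreened Coulomb potential, and the crystal is designed for the proof and does not model a particular material.

\section{Preliminaries}

The constants $C,c>0$ may change from line to line and never depend on $L$. We write $\varrho$ for the graph distance in $\Lambda$ and $B(x,R)$ for its closed balls. They are connected, and $|B(x,R)|\le CR^d$ for $R\ge1$.

\subsection{Fock spaces and spin}
Suppose that a Hilbert space $\fh_x$ is given for each $x\in\Lambda$. For $X\subset\Lambda$ put $\fh_X=\bigoplus_{x\in X}\fh_x$, and let $\F_X$ be the fermionic Fock space over $\fh_X\otimes\C^2$. The particle number and the spin generate an action of $U(2)$ on $\F_X$. An operator or form is \emph{invariant} if it commutes with this action. It is then even, so it extends as $A\otimes1$ to $\F_\Lambda\cong\F_X\otimes\F_{\Lambda\setminus X}$. We say that the extension is \emph{supported} in $X$. Invariant operators with disjoint supports commute.

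The $k$-particle states of spin $k/2$ form the subspace $\bigwedge^k\fh_X\otimes\Sym^k\C^2$. An invariant operator acts on the first factor of this subspace only.

\subsection{The Heisenberg ferromagnet}
We regard the space $\Sym^n\C^2$ at each site as a subspace of $(\C^2)^{\otimes n}$. Let $\pi$ transpose a factor belonging to $x$ with a factor belonging to $y\ne x$. If $\psi$ is symmetric within each site, then
\begin{equation}\label{e:swap}
\langle\psi,(1-\pi)\psi\rangle=2n^{-2}\langle\psi,\He_{xy}\psi\rangle .
\end{equation}
Let $\He_X$ be the sum of the $\He_{xy}$ over the bonds inside $X$.

\begin{lemma}\label{l:heis}
Let $X$ be connected, and let $F_X$ be the projection onto the states of maximal spin in $(\Sym^n\C^2)^{\otimes X}$. Then $1-F_X\le C|X|^4\He_X$.
\end{lemma}

\begin{proof}
Put $S_0=n|X|/2$. On states of spin $S$, the sum of $1-\pi$ over all transpositions of the $n|X|$ factors equals $S_0(S_0+1)-S(S+1)$. This sum therefore dominates $1-F_X$. A transposition within a site fixes $\psi$. Any other is a product of at most $2|X|$ transpositions $\pi_i$ between neighboring sites, so $\|(1-\pi)\psi\|\le\sum_i\|(1-\pi_i)\psi\|$. Now use \eqref{e:swap} and $(1-\pi)^2=2(1-\pi)$.
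\end{proof}

\subsection{Cells with one hole}\label{s:cell}
Join points of $Q$ at distance $1$. The resulting graph is bipartite. It is $2$-connected, since it is covered by unit squares linked through common edges. In the Fock space over $\ell^2(Q)\otimes\C^2$, let $G$ be the projection onto states with no doubly occupied site. Let
\[
\mathsf T=-\sum_{|a-b|=1}\ \sum_{\sigma=\uparrow,\downarrow}c^*_{a\sigma}c_{b\sigma},
\]
where the first sum is over ordered pairs.

\begin{lemma}\label{l:cell}
There are $\nu,e\in\R$, $\gamma>0$ and a unit vector $\phi\in\bigwedge^n\ell^2(Q)$ such that the operator $k^{\rm lat}=\gamma^{-1}G(\mathsf T-\nu N-e)G$ in $\Ran G$ has kernel $\phi\otimes\Sym^n\C^2$, and the rest of its spectrum lies in $[1,\infty)$.
\end{lemma}

\begin{proof}
Let $\nu_1$ be the largest eigenvalue of the adjacency matrix of $Q$, with positive unit eigenvector $(\xi_a)$. Let $e(p)$ be the lowest eigenvalue of $G\mathsf TG$ on states with $p$ empty sites. Clearly $e(0)=0$.

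For $p=1$ we follow the proof of Nagaoka's theorem in \cite{Ta1}. Order $Q$, and let $\epsilon_a=\pm1$ distinguish its two sublattices. Use the basis $\epsilon_ac_{a\uparrow}\prod_{b\in Q}c^*_{b\sigma_b}|0\rangle$ with $\sigma_a=\uparrow$. A state is then a family of vectors $\psi_a\in(\C^2)^{\otimes(Q\setminus a)}$, and
\[
\langle\psi,\mathsf T\psi\rangle=-\sum_{|a-b|=1}\langle\psi_b,m_{ba}\psi_a\rangle,
\]
where the unitary map $m_{ba}$ moves the spin at $b$ to $a$. This is at least $-\nu_1\|\psi\|^2$. Equality holds exactly when $\psi_a=\xi_a\zeta_a$ with $m_{ba}\zeta_a=\zeta_b$ on every edge. In that case $\zeta_a$ is fixed by all permutations produced by moving the hole around closed paths.

By Wilson's theorem \cite{Wi}, on a $2$-connected simple graph which is not a polygon and has more than seven vertices, these permutations include all even ones. As $\bigwedge^n\C^2=0$, the vector $\zeta_a$ is symmetric. Thus $e(1)=-\nu_1$, and the minimizers are
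\begin{equation}\label{e:nag}
\psi_a=\xi_a\zeta,\qquad \zeta\in\Sym^n\C^2 .
\end{equation}

For $p\ge2$, decompose $\psi$ according to the set $Y$ of holes. Then $|\langle\psi,\mathsf T\psi\rangle|\le\sum\|\psi_Y\|\|\psi_{Y'}\|$, summed over ordered pairs which differ by one step of one hole. The right side is the adjacency form of the Cartesian power $Q^p$, evaluated on a function of norm $\|\psi\|$ which vanishes on the diagonals. The top eigenvalue $p\nu_1$ of this form is simple and has a strictly positive eigenvector. Hence $e(p)>-p\nu_1$.

If $\nu<\nu_1$ is close to $\nu_1$, then $e(p)+p\nu$ is negative for $p=1$ only. This proves the lemma.
\end{proof}

We next couple two cells. The boxes $\{0,\dots,3\}^d+x$ and $\{0,\dots,3\}^d+y$, for distinct $x,y\in\Gamma$, are at distance at least $3$ unless $x\sim y$. If $x\sim y$, they share one corner $a$. Suppose that $y$ is the upper box. Then $a$ belongs to $Q+y$ and has been removed from $Q+x$. The only pairs at distance $1$ between the two cells join $a$ to its $d$ neighbors $b_1,\dots,b_d$ in $Q+x$, and these lie in one sublattice. Put
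\begin{equation}\label{e:T}
T_{xy}=-\gamma^{-1}G_xG_y\sum_{i,\sigma}\bigl(c^*_{b_i\sigma}c_{a\sigma}+c^*_{a\sigma}c_{b_i\sigma}\bigr)G_xG_y ,
\end{equation}
where subscripts refer to the copies of $Q$. Let $P_x$ be the projection onto the kernel of $k_x^{\rm lat}$ in $\Ran G_x$.

\begin{lemma}\label{l:exchange}
There are $c_0\in\R$ and $I_0>0$ such that, on $\Ran P_xP_y$,
\[
P_xP_yT_{xy}(k^{\rm lat}_x+k^{\rm lat}_y)^{-1}T_{xy}P_xP_y=c_0-I_0\He_{xy}.
\]
\end{lemma}

\begin{proof}
Apply $T_{xy}$ to the state with spin part $\zeta\in\Sym^n\C^2\otimes\Sym^n\C^2$. The two directions of hopping give different particle numbers in $x$, so they contribute separately.

By \eqref{e:nag}, hopping from $y$ to $x$ gives the vector
\[
\pm\gamma^{-1}(c_a\phi)\otimes\sum_i\xi_{b_i}\iota_i\zeta .
\]
Here $c_a\phi\neq0$ is the orbital state left in $y$. The isometry $\iota_i$ puts one spin of $y$ at $b_i$, and the $n$ spins of $x$ at the other sites of $x$. There are no relative signs, because $\epsilon_{b_i}$ does not depend on $i$.

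The cell $x$ is now full, so $k_x^{\rm lat}$ acts as a positive scalar. The cell $y$ still has maximal spin, so $k^{\rm lat}_y$ acts on $c_a\phi$ only. The contribution is therefore a positive multiple of
\[
\Bigl\|\sum_i\xi_{b_i}\iota_i\zeta\Bigr\|^2=\sum_i\xi_{b_i}^2\|\zeta\|^2+\sum_{i\ne j}\xi_{b_i}\xi_{b_j}\langle\zeta,\pi\zeta\rangle ,
\]
with $\pi$ as in \eqref{e:swap}. The last sum is nonempty because $d\ge2$.

For hopping from $x$ to $y$ there is only one receiving site, and the same calculation gives a multiple of $\|\zeta\|^2$. Now apply \eqref{e:swap}. By the reflection symmetries of $Q$, the constants are the same for all bonds.
\end{proof}

\section{Equivalence of ground state projections and stability of ferromagnetism}\label{s:abs}

This section treats an abstract lattice system. The spaces $\fh_x$ may be infinite-dimensional and the perturbations unbounded.

\subsection{The general result}
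Fix $M,I_0>0$, and let $0<\tau<1$. We make the following assumptions.

\begin{itemize}
\item[(H1)] For each $x$, $k_x$ is an invariant self-adjoint operator in $\F_x$. Its kernel is $\phi_x\otimes\Sym^n\C^2$ for a unit vector $\phi_x\in\b\bigwedge^n\fh_x$. If $P_x$ is the projection onto this kernel, then $k_x\ge1-P_x$.
\item[(H2)] For each pair $x\ne y$, $W_{xy}$ is an invariant form supported in $\{x,y\}$, and $0\le W_{xy}\le\tau^6e^{-2\varrho(x,y)}k_xk_y$. For each fixed particle number, $W_{xy}$ is bounded by some multiple of $k_x+k_y$.
\end{itemize}
Forms are considered on vectors with finitely many particles which lie in the form domain of $\sum k_x$. Put
\[
H^0_X=\sum_{x\in X}k_x+\sum_{\{x,y\}\subset X}W_{xy},\qquad D_X=(1+H_X^0)^{1/2},\qquad P_X=\prod_{x\in X}P_x .
\]
We call $H^0=H^0_\Lambda$ the \emph{model operator}. By (H2), $W_{xy}P_x=0$. Hence $H^0_X$ commutes with every $P_x$, and $H_X^0\ge1-P_X$.

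We extend $\He_{xy}$ by zero from $\Ran P_xP_y$ to $\F_{\{x,y\}}$, and $F_X$ by zero from $\Ran P_X$ to $\F_X$. For connected $X$, Lemma~\ref{l:heis} gives
\begin{equation}\label{e:localgap}
1-F_X\le C|X|^4(H^0_X+\He_X).
\end{equation}

For a form $A$ supported in $X$, let $|A|=\|D_X^{-1}AD_X^{-1}\|$. This norm does not increase when $X$ is enlarged. Let $R\ge1$ be an integer. We write $\|\Phi\|_R\le\eps$ if
\[
\Phi=\sum_{x}\sum_{Y\ni x}\Phi_{x,Y},\qquad \max_x\sum_{Y\ni x}e^{|Y|/R}|\Phi_{x,Y}|\le\eps .
\]
Here $Y$ runs over connected sets, and $\Phi_{x,Y}$ is an invariant symmetric form supported in the $R$-neighborhood of $Y$. The condition becomes weaker as $R$ increases.

\begin{itemize}
\item[(H3)] For each bond $X=\{x,y\}$, $T_{xy}$ is an invariant symmetric operator supported in $X$, with $\|T_{xy}\|\le M$ and $P_xT_{xy}P_x=P_yT_{xy}P_y=0$. Moreover, for some $c_0\in\R$,
\[
P_XT_{xy}(H^0_X)^{-1}T_{xy}P_X=c_0P_X-I_0\He_{xy}.
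\]
\item[(H4)] $\|\Phi\|_1\le\tau^3$.
\end{itemize}

\begin{thm}\label{t:abs}
There are $\tau_0,C>0$, depending only on $d,n,M,I_0$, with the following property. Let $\tau\le\tau_0$, assume {\rm(H1)--(H4)}, and put $H=H^0+\tau\sum_{x\sim y}T_{xy}+\Phi$. Then there are an invariant unitary operator $\U$, preserving the form domain, and a number $e_*$ such that
\[
(1-C\tau^{1/2})(H^0+\tau^2I_0\He)\le\U^*H\U-e_*\le(1+C\tau^{1/2})(H^0+\tau^2I_0\He).
\]
In particular, the ground state projection of $H$ is $\U F_\Lambda\U^*$.
\end{thm}

\subsection{Local rotations}
An \emph{$R$-generator of size $\eta$} is a finite sum $K=\sum K_i$ of invariant skew-adjoint operators, where $K_i$ is supported in a set $X_i\subset B(x_i,R)$ and
\[
\sum_{i:\,x_i=x}\|D_{X_i}K_i\|\le\eta\quad\text{for every }x.
\]
Commutators are taken in the sense of forms, and $\ad A=[A,K]$.

\begin{lemma}\label{l:ad}
Let $K$ be an $R$-generator of size $\eta$, with $R\ge2$.
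\begin{enumerate}
\item If $X_i\subset X$, then $\|D_XK_iD_X^{-1}\|\le\|D_{X_i}K_i\|$.
\item If $z\in X_i$ and $y\notin X_i$, then $|[W_{zy},K_i]|\le2\tau^3e^{-\varrho(z,y)}\|D_{X_i}K_i\|$.
\item $\|[H^0,K]\|_R\le CR^d\eta$.
\item If $\|A\|_R\le\eps$, then $\|\ad^kA/k!\|_{2R}\le(CR^{d+1}\eta)^k\eps$ for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (H2), $D_X^2\le D_{X_i}^2D_{X\setminus X_i}^2$. Since $K_i$ commutes with the second factor,
\[
\|D_XK_i\Psi\|\le\|D_{X_i}K_i\|\,\|D_{X\setminus X_i}\Psi\|\le\|D_{X_i}K_i\|\,\|D_X\Psi\|.
\]

(2) Put $X=X_i\cup\{y\}$. We have $W_{zy}\le D_X^2$. By (H2) we also have
\[
\langle K_i\Psi,W_{zy}K_i\Psi\rangle\le\tau^6e^{-2\varrho(z,y)}\|D_{X_i}K_i\|^2\|k_y^{1/2}\Psi\|^2.
\]
Apply the Cauchy--Schwarz inequality for the form $W_{zy}$.

(3) The form $[H^0,K_i]$ is the sum of $[H^0_{X_i},K_i]$ and the terms in (2). For the first term take $Y=\{x_i\}$ and use (1). For the others let $Y$ be a shortest path from $x_i$ to $y$, so that $|Y|\le1+R+\varrho(z,y)$. Then sum over $y$ and $z$.

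(4) A term supported in the $R$-neighborhood of $Y$ commutes with $K_i$ unless $x_i$ is within $2R$ of $Y$. There are at most $CR^d|Y|$ such sites. For each of them we join $x_i$ to $Y$ by a path, which adds at most $2R$ points. By (1), the terms of $\ad^kA_{x,Y}/k!$ have total norm at most
\[
|A_{x,Y}|(CR^d\eta)^k\frac{(|Y|+2kR)^k}{k!}\le|A_{x,Y}|(2CR^{d+1}\eta)^ke^{|Y|/2R+k}.
\]
Their weights at scale $2R$ are at most $e^{|Y|/2R+k}$. Multiplying the two bounds gives (4).
\end{proof}

By (1), $K$ is bounded for the norm $\|D_\Lambda\cdot\|$. So the expansion $e^{-K}Ae^K=\sum_k\ad^kA/k!$ is valid for all the forms considered here.

A form $Z$ supported in $X$ is called \emph{adapted} if it is invariant and symmetric, and $ZF_X=0$. Since $D_XF_X=F_X$, such a form satisfies
\begin{equation}\label{e:adapted}
\pm Z\le|Z|\,(1-F_X+H^0_X).
\end{equation}
A sum $\sum_xZ_x$ has \emph{type} $(R,\zeta)$ if each $Z_x$ is adapted with support $B(x,R)$ and $|Z_x|\le\zeta$. The next proposition makes a perturbation adapted, up to a quadratic error.

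\begin{prop}\label{p:step}
There are $c,C>0$ such that the following holds. Let $R\ge4$, and let $Z$ be a finite sum of forms of types $(R_i,\zeta_i)$, with $1\le R_i\le R$ and $\sum_iR_i^d\zeta_i\le c$. Let $\|\Phi\|_R\le\eps\le e^{-2}$. Put
\[
q=\lceil2\log(1/\eps)\rceil,\qquad R'=8qR,
\]
and assume that $(R')^{d+1}\eps\le c$. Then there is a generator $K$ of size $C\eps$ such that
\[
e^{-K}(H^0+Z+\Phi)e^K=e'+H^0+Z+Z'+\Phi',
\]
where $e'\in\R$, $|e'|\le|\Lambda|\eps$, $Z'$ has type $(R',C(R')^d\eps)$, and $\|\Phi'\|_{R'}\le C(R')^{2d+2}\eps^2$.
\end{prop}

\begin{proof}
Let $\F^\uparrow$ be the space of states with $n|\Lambda|$ particles, all with spin up. It contains the product state $\Omega$ which spans $P_\Lambda\F^\uparrow$. On $\F^\uparrow$ we have $F_X=P_X$, so the right side of \eqref{e:adapted} is at most $2|Z|H_X^0$. Summing, we obtain for small $c$
\begin{equation}\label{e:half}
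Z\Omega=0,\qquad \pm Z\le\tfrac12H^0\quad\text{on }\F^\uparrow .
\end{equation}
On $\F^\uparrow\ominus\C\Omega$ we have $H^0\ge1$. There we use the norms $\|f\|_\pm=\|(H^0)^{\pm1/2}f\|$, and regard forms as maps from the $+$ space to the $-$ space.

Fix $x$. Let $\Phi_x$ be the sum of the $\Phi_{x,Y}$ with $|Y|\le qR$. Write $\Phi_x\Omega=e_x\Omega+f$ with $f\perp\Omega$. Then $|e_x|\le\eps$ and $\|f\|_-\le2\eps$. Define
\[
u=-\sum_{k=0}^{q-1}\bigl(-(H^0)^{-1}Z\bigr)^k(H^0)^{-1}f .
\]
By \eqref{e:half},
\begin{equation}\label{e:u}
\|u\|_+\le4\eps,\qquad \|(H^0+Z)u+f\|_-\le2^{-q}\|f\|_-\le2\eps^2 .
\end{equation}

Call a vector \emph{localized} in $X$ if it is fixed by $P_y$ for all $y\notin X$. The operator $(H^0)^{-1}$ preserves this property. A term of $Z$ whose support misses $X$ annihilates the vectors of $\F^\uparrow$ localized in $X$. Hence each application of $Z$ enlarges $X$ by a distance of at most $2R$. Since $f$ is localized in $B(x,(q+1)R)$, the vector $u$ is localized in $B=B(x,r)$, where $r=4qR$.

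The factors of $\Omega$ and $u$ in $\F_B$ are therefore given by orthogonal vectors $\phi_B,u_B\in\bigwedge^{n|B|}\fh_B$. Put
\[
K_x=\bigl(|u_B\rangle\langle\phi_B|-|\phi_B\rangle\langle u_B|\bigr)\otimes1\quad\text{on }\textstyle\bigwedge^{n|B|}\fh_B\otimes\Sym^{n|B|}\C^2,
\]
and $K_x=0$ on the rest of $\F_B$. This operator is invariant, $K_x\Omega=u$, and $\|D_BK_x\|\le C\eps$. So $K=\sum_xK_x$ is an $r$-generator of size $C\eps$.

Let $B'=B(x,R')$, where $R'=2r$, and consider
\[
A_x=\Phi_x-e_x+[H^0_{B'}+Z,K_x].
\]
This form is supported in $B'$, and $|A_x|\le Cr^d\eps$. Moreover $A_x\Omega=(H^0+Z)u+f$, which is orthogonal to $\Omega$.

Put $F=F_{B'}$. The group $U(2)$ acts irreducibly on $F\F_{B'}$, so the invariant map $A_xF$ is determined by $A_x\Omega$. By \eqref{e:u} and Schur's lemma, $FA_xF=0$ and $|A_xF|\le2\eps^2$. Set $Z'_x=(1-F)A_x(1-F)$, $Z'=\sum Z'_x$ and $e'=\sum e_x$. The remainder $\Phi'$ has four parts, which we estimate at scale $R'$.
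\begin{itemize}
\item The terms $\Phi_{x,Y}$ with $|Y|>qR$ contribute at most $e^{-q/2}\eps\le\eps^2$.
\item The terms $A_xF+FA_x$ contribute at most $C\eps^2$.
\item The terms $[W_{zy},K_x]$ with $z\in B$ and $y\notin B'$ have $\varrho(z,y)>r$. By Lemma~\ref{l:ad}(2) they contribute at most $Cr^de^{-r/4}\eps\le Cr^d\eps^2$.
\item The series $\sum_{k\ge1}\ad^k\Phi/k!$ and $\sum_{k\ge2}\ad^k(H^0+Z)/k!$ contribute at most $Cr^{2d+2}\eps^2$, by Lemma~\ref{l:ad}(3) and (4).\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem~\ref{t:abs}}
We first extract the exchange interaction. For a bounded invariant symmetric operator $A$ supported in $X$, write $P=P_X$ and put
\[
A^{\rm o}=P^\perp AP+PAP^\perp,\qquad \mathsf K(A)=PAP^\perp(H_X^0)^{-1}-(H^0_X)^{-1}P^\perp AP .
\]
Then $[H_X^0,\mathsf K(A)]=-A^{\rm o}$ and $\|D_X\mathsf K(A)\|\le3\|A\|$. For intersecting bonds $b,b'$ define
\[
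M_{bb'}=[T_b-\tfrac12T_b^{\rm o},\mathsf K(T_{b'})],
\]
with support $b\cup b'$. Let $K=\tau\sum_b\mathsf K(T_b)+\tau^2\sum_{b,b'}\mathsf K(M_{bb'})$. Expanding by means of Lemma~\ref{l:ad}, with $R=2$, we get
\[
e^{-K}He^K=H^0+\tau\sum_b(T_b-T_b^{\rm o})+\tau^2\sum_{b,b'}(M_{bb'}-M^{\rm o}_{bb'})+\Phi_0,
\]
where $\|\Phi_0\|_4\le\eps_0:=C\tau^3$. The boundary commutators of Lemma~\ref{l:ad}(2) have been included in $\Phi_0$.

Suppose that $b\ne b'$, and let $y\in b'\setminus b$. Then $P_y\mathsf K(T_{b'})P_y=0$ by (H3), so $P_{b\cup b'}M_{bb'}P_{b\cup b'}=0$. For $b=b'$, (H3) gives
\[
P_bM_{bb}P_b=-P_bT_b(H^0_b)^{-1}T_bP_b=I_0\He_b-c_0+c_0P_b^\perp,
\]
and $|c_0|\le M^2$. Consequently
\begin{equation}\label{e:first}
e^{-K}He^K=e_0+H^0+\tau^2I_0\He+Z_*+\Phi_0,\qquad e_0\in\R .
\end{equation}
Here $Z_*$ is a sum of operators $A$ of norm $O(\tau)$, one for each connected set $X$ of at most three sites, with $AP_X=0$. In particular $\pm Z_*\le C\tau H^0$, and $\tau^2I_0\He+Z_*$ has type $(4,C\tau)$.

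We now iterate Proposition~\ref{p:step}, with
\[
R_0=4,\qquad\eps_{j+1}=\eps_j^{3/2},\qquad R_{j+1}=8\lceil2\log(1/\eps_j)\rceil R_j .
\]
Let $\theta=1/(100d)$. If $\tau$ is small, then $4R_{j+1}/R_j\le\eps_j^{-\theta/3}$ for all $j$. By induction, $R_{j+1}\le\eps_j^{-\theta}$. Hence the error after step $j$ is at most $CR_{j+1}^{2d+2}\eps_j^2\le\eps_{j+1}$. The adapted part $Z^{(j+1)}$ produced at this step has type $(R_{j+1},\zeta_{j+1})$, with $\zeta_{j+1}=CR_{j+1}^d\eps_j$. Thus
\begin{equation}\label{e:sum}
\sum_{j\ge1}R_j^{5d}\zeta_j\le C\sum_{j\ge0}\eps_j^{1-6d\theta}\le\tau^{5/2}
\end{equation}
for small $\tau$. In particular, the hypotheses of the proposition hold at every step.

The sizes of the generators are summable. For fixed $\Lambda$, Lemma~\ref{l:ad}(1) shows that the products of the rotations, and their inverses, converge in operator norm. This holds both in $\F_\Lambda$ and for the norm $\|D_\Lambda\cdot\|$. The limit $\U$ is invariant and unitary, and
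\[
\U^*H\U=e_*+H^0+\tau^2I_0\He+Z_*+\sum_{j\ge1}Z^{(j)} .
\]
Each site lies in at most $CR_j^d$ balls of radius $R_j$. So \eqref{e:adapted}, \eqref{e:localgap} and \eqref{e:sum} give
\[
\pm\sum_{j\ge1}Z^{(j)}\le C\sum_{j\ge1}R_j^{5d}\zeta_j\,(H^0+\He)\le C\tau^{1/2}(H^0+\tau^2I_0\He).
\]
Together with the bound on $Z_*$, this proves the theorem. \qed

\section{The one-electron operator}\label{s:one}

We return to the crystal \eqref{e:crystal}. From now on $s$ is fixed, $\tau=e^{-s}$, and $\ell\to\infty$. Let $\mathcal A$ be the set of atoms in $\T_L$, and $Q_x$ the set of atoms in the cell $x$. Bonds inside a cell have length $\ell$. The bonds between cells described in Section~\ref{s:cell} have length $((\ell+s)^2+(d-1)s^2)^{1/2}=\ell+s+o(1)$. All other pairs of atoms are at distance at least $1.4\,\ell$.

Consider a family of numbers indexed by tuples of cells of a fixed length, and depending on $\ell$ and $L$. We call it \emph{negligible} if, for every $m$, it is bounded by $o(1)e^{-m\varrho_*}$ as $\ell\to\infty$. Here $\varrho_*$ is the diameter of the tuple, and $o(1)$ is uniform in the tuple and in $L$. On $\T_L$, the distance is written $|u-u'|$.

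\subsection{Equivalence of spectral projections}
Put $h=-\Delta+V+1$. Let $\varphi>0$ be the normalized ground state of $-\Delta+v$. It is radial and solves $\Delta\varphi=\varphi$ outside a ball. Thus $\varphi(r)\sim cr^{-(d-1)/2}e^{-r}$ and $|\varphi'(r)|\le Ce^{-r}$.

Choose a smooth radial cut-off $\vartheta$, equal to $1$ on $|u|\le2$ and to $0$ on $|u|\ge3$. Put
\[
\varphi_a(u)=\vartheta((u-a)/\ell)\,\varphi(u-a),\qquad\beta=e^{-4\ell/5}.
\]
Let $\tau_{ab}$ be $1$ for a bond inside a cell, $\tau$ for a bond between cells, and $0$ for all other pairs, including $a=b$.

\begin{prop}\label{p:one}
There is $\alpha\in(0,1/10]$ such that, for large $\ell$, the operator $h$ has a spectral projection $E$ whose range has an orthonormal basis $(\omega_a)_{a\in\mathcal A}$, and:
\begin{enumerate}
\item $h(1-E)+E\ge c(1-\Delta)$;
\item $\|e^{\alpha|\cdot-a|}(\omega_a-\varphi_a)\|_{H^1}\le C\beta$;
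\item the numbers $t^{-1}\langle\omega_a,h\omega_b\rangle+\tau_{ab}$ are negligible, where $t=c_v\varphi(\ell)$ and $c_v>0$ depends only on $v$.
\end{enumerate}
\end{prop}

\begin{proof}
For operators between the spaces $\ell^2(\mathcal A)$, $L^2$ and $H^1$, let $\|A\|_{(\alpha)}$ be the supremum of $\|e^fAe^{-f}\|$ over real $\alpha$-Lipschitz functions $f$ on $\T_L$. These norms are submultiplicative.

Let $(e_a)$ be the standard basis of $\ell^2(\mathcal A)$, and define $U_0e_a=\varphi_a$. The supports of the $\varphi_a$ have bounded overlap. The function $h\varphi_a$ is the sum of $\sum_{b\ne a}v(\cdot-b)\varphi_a$ and a cut-off error supported in $|u-a|\ge2\ell$. For $\alpha\le1/10$ and large $\ell$, it follows that
\begin{equation}\label{e:trial}
\|U_0\|_{(\alpha)}\le C,\qquad\|U_0^*U_0-1\|_{(\alpha)}\le\beta,\qquad\|hU_0\|_{(\alpha)}\le\beta .
\end{equation}

Choose $g\in(0,1]$ with $-\Delta+v+1\ge g(1-|\varphi\rangle\langle\varphi|)$. Apply the IMS localization formula to the balls of radius $\ell/4$ about the atoms and to the complement of the balls of radius $\ell/5$. It shows that $h\ge g-C\ell^{-2}$ on a subspace of codimension $|\mathcal A|$. By \eqref{e:trial}, $h$ has at least $|\mathcal A|$ eigenvalues in $[-2\beta,2\beta]$. So it has exactly this many there, and the rest of its spectrum lies in $[g/2,\infty)$. Let $E$ be the projection belonging to these eigenvalues. The operator in (1) is at least $g/2$ and at least $-\Delta-C$, which proves (1).

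The form $e^fhe^{-f}-h$ has norm $O(\alpha)$ on $H^1$. For small fixed $\alpha$, the resolvent $(z-h)^{-1}:L^2\to H^1$ is therefore bounded in $\|\cdot\|_{(\alpha)}$ on the circle $|z|=g/4$ (this is the argument of \cite{CT}). We have
\[
EU_0-U_0=\frac1{2\pi i}\oint_{|z|=g/4}z^{-1}(z-h)^{-1}hU_0\,dz .
\]
Hence $EU_0=U_0+O(\beta)$ in $\|\cdot\|_{(\alpha)}$, as a map into $H^1$. In particular $EU_0$ is a bijection onto $\Ran E$. As in \cite{KMS}, we take its polar part
\[
U=EU_0(U_0^*EU_0)^{-1/2},\qquad U^*U=1,\quad UU^*=E,
\]
and put $\omega_a=Ue_a$. The binomial series gives $U=U_0+O(\beta)$ in the same norm. This proves (2).

By \eqref{e:trial},
\[
U^*hU=U^*(hU_0)(U_0^*EU_0)^{-1/2}=U_0^*hU_0+O(\beta^2)
\]
in $\|\cdot\|_{(\alpha)}$, and $\beta^2/t\to0$. The entry $\langle\varphi_b,h\varphi_a\rangle$ vanishes if $|a-b|>6\ell$. It is $O(e^{-1.3\ell})$ unless $a,b$ form a bond. For a bond it equals $\langle\varphi_b,v(\cdot-b)\varphi_a\rangle+O(e^{-1.3\ell})$.

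In the last case $\Delta\varphi_a=\varphi_a$ near $b$. The mean of $\varphi_a$ over the sphere of radius $r$ about $b$ is therefore $\varphi(|a-b|)j(r)$, where $j>0$ is the regular radial solution with $j(0)=1$. So the main term is $-c_v\varphi(|a-b|)$, with $c_v=-\int v\varphi j>0$. Since $\varphi(\ell+s+o(1))/\varphi(\ell)\to\tau$, we obtain (3).
\end{proof}

\subsection{Localization of the remaining states}
We must also distribute the states in $\Ran(1-E)$ among the cells. We do this by an isometry into a larger space.

Choose real smooth functions $\chi_x$ on $\T_L$ with $\sum_x\chi_x^2=1$ and $|\nabla\chi_x|\le C/\ell$. We take $\chi_x$ to be supported in an open set $O_x$ which lies within $C\ell$ of $Q_x$ and stays at distance at least $\ell/4$ from the atoms of the other cells. Put
\[
\fk_x=L^2(O_x),\qquad\fk=\bigoplus_x\fk_x,\qquad J:L^2(\T_L)\to\fk,\quad Jf=(\chi_xf)_x .
\]
The map $J$ is an isometry. On $\fk_x$, the symbol $\Delta$ denotes the Dirichlet Laplacian, and $H^1$ means $H^1_0(O_x)$.

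Our one-particle spaces are $\fh_x=\ell^2(Q_x)\oplus\fk_x$ and $\fh=\bigoplus_x\fh_x$. Particles in the first summand are called \emph{bound}, and those in the second \emph{excited}. Define an isometry $\Theta:L^2(\T_L)\to\fh$, a contraction $B:\fh\to\fk$ and a form $\tilde h$ on $\fk$ by
\begin{gather*}
\Theta f=(U^*f,\ J(1-E)f),\qquad B(c,f)=JUc+(1-JEJ^*)f,\\
\tilde h=J\bigl(h(1-E)+E\bigr)J^*+(1-JJ^*)(1-\Delta)(1-JJ^*).
\end{gather*}
The subspace $\Ran\Theta$ reduces $U^*hU\oplus\tilde h$, and $\Theta$ identifies the restriction with $h$. The definitions also give
\begin{equation}\label{e:B}
B\Theta=J,\qquad B\Theta\Theta^*=JJ^*B .
\end{equation}
Subscripts on operators will denote their blocks with respect to the cells.

\begin{lemma}\label{l:blocks}
\begin{enumerate}
\item The blocks $B_{xx}$ are uniformly bounded as maps from $\ell^2(Q_x)\oplus H^1$ to $H^1$. For $z\ne x$, the Hilbert--Schmidt norm of $B_{zx}:\fh_x\to H^1$ is at most $Ce^{-c\ell\varrho(z,x)}$.
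\item We have $\tilde h\ge c(1-\Delta)$. For $x\ne y$, the norms of the forms $\tilde h_{xy}$ on $H^1\times H^1$ are negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{p:one}(2), $\|\chi_z\omega_a\|_{H^1}\le Ce^{-c\ell\varrho(z,x)}$ for $a\in Q_x$. This bounds the blocks of $JU$, which have rank at most $|Q|$. Since $JEJ^*=(JU)(JU)^*$, we get (1).

The lower bound in (2) follows from Proposition~\ref{p:one}(1) and the inequality $\|f\|_{H^1}\le C\|J^*f\|_{H^1}+\|(1-JJ^*)f\|_{H^1}$.

For the remaining claim write $h(1-E)+E=1-\Delta+V+U(1-U^*hU)U^*$. The gradient commutes with $J$ and $J^*$ up to multiplication operators of norm $O(\ell^{-1})$. Hence
\[
J(1-\Delta)J^*+(1-JJ^*)(1-\Delta)(1-JJ^*)=1-\Delta+O(\ell^{-1})
\]
as forms on $H^1$, and the blocks of the error vanish unless $O_x$ meets $O_y$. The operator $JVJ^*$ is block diagonal, since only one $\chi_x$ is nonzero near each atom. The off-diagonal blocks of $JU(1-U^*hU)(JU)^*$ are negligible, by the bounds on $JU$ and Proposition~\ref{p:one}(3).
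\end{proof}

\section{The many-electron operator}

\subsection{Decomposition of the repulsion}
By \eqref{e:w} with $\kappa=1$, we have $w_L(u)\le C|u|^{-1}e^{-9|u|/5}$ on $\T_L$. For $d\ge2$ the function $|u|^{-1}$ is form bounded by $1-\Delta$. So multiplication by $w_L(u-u')$ on $\fk_z\otimes\fk_{z'}$ satisfies
\begin{equation}\label{e:hardy}
w_L\le Ce^{-\dist(O_z,O_{z'})}(1-\Delta)\otimes1,
\end{equation}
and the same holds with the two factors exchanged.

Let $\mathsf a$ be a map from $\fh\otimes\fh$ to a Hilbert space. For an $N$-particle state $\Psi$, let $\hat{\mathsf a}\Psi$ be $\binom N2^{1/2}$ times the result of applying $\mathsf a$ to the first two orbital variables. The form $\langle\hat{\mathsf a}'\Psi',\hat{\mathsf a}\Psi\rangle$ is a spin-independent two-body interaction. It is supported in the cells on which $\mathsf a$ and $\mathsf a'$ act. If $p,p'\ge0$ are one-particle operators, then
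\begin{equation}\label{e:pauli}
\mathsf a^*\mathsf a\le p\otimes p'\quad\text{implies}\quad\|\hat{\mathsf a}\Psi\|^2\le(\operatorname{Tr}p)\,\langle\Psi,\dG(p')\Psi\rangle .
\end{equation}
Here $\dG$ is second quantization. Indeed, by the Pauli principle $\dG(p)\le2\operatorname{Tr}p$ on the $N-1$ particles other than the one on which $p'$ acts.

Put $A=w_L^{1/2}(B\otimes B)$. Its blocks are
\[
A^{zz'}_{xy}=w_L^{1/2}(B_{zx}\otimes B_{z'y}):\fh_x\otimes\fh_y\to\fk_z\otimes\fk_{z'} .
\]
Let $\Pi$ be the projection onto the span of the $e_a\otimes e_b$ with $a\ne b$, and let $\Pi'$ be the projection onto $\fk\otimes\fk$. Write $A=A^0+A^1$, where the only nonzero blocks of $A^0$ are
\[
\mathsf a_{xx}=A^{xx}_{xx}(1-\Pi),\qquad\mathsf a_{xy}=A^{xy}_{xy}\Pi'\quad(x\ne y).
\]

We now let $G_x$ denote the projection in $\F_x$ onto states with no excited particle and no doubly occupied atom. Its range is the space $\Ran G$ of Section~\ref{s:cell}. Let $\K_x=\dG((1-\Delta)|_{\fk_x})$, and define the form
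\[
g_x=\dG(\tilde h_{xx})+\hat{\mathsf a}_{xx}^*\hat{\mathsf a}_{xx}.
\]

\begin{lemma}\label{l:g}
For large $\ell$, we have $g_xG_x=0$ and $g_x\ge c(\K_x+1-G_x)$.
\end{lemma}

\begin{proof}
The first claim follows from the factor $1-\Pi$. Lemma~\ref{l:blocks}(2) gives $g_x\ge c\K_x$. It remains to control double occupancy.

Define $\mathsf a$ like $\mathsf a_{xx}$, but with $\min(w_L,1)$ in place of $w_L$. Then $\|\mathsf a\|\le1$ and $\|\hat{\mathsf a}\Psi\|\le\|\hat{\mathsf a}_{xx}\Psi\|$. Write $\Psi=\sum_k\Psi_k\in\F_x$, where $\Psi_k$ has $k$ excited particles.

Project $\hat{\mathsf a}\Psi$ onto the states in which all particles after the first two are bound. This projection fixes $\hat{\mathsf a}\Psi_0$ and annihilates $\hat{\mathsf a}\Psi_k$ for $k\ge3$. The states $\Psi_1$ and $\Psi_2$ have at most $2|Q|+2$ particles. Therefore
\[
\|\hat{\mathsf a}\Psi_0\|\le\|\hat{\mathsf a}\Psi\|+C\|\Psi_1+\Psi_2\|\le C\langle\Psi,g_x\Psi\rangle^{1/2}.
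\]

By Proposition~\ref{p:one}(2), the Gram matrix of the vectors $\mathsf a(e_a\otimes e_a)$, $a\in Q_x$, tends to the identity multiplied by
\[
\iint\varphi(u)^2\min(w(u-u'),1)\,\varphi(u')^2\,du\,du'>0 .
\]
Hence $\|\hat{\mathsf a}\Psi_0\|\ge c\|(1-G_x)\Psi_0\|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l:rest}
Each block $\mathsf a:\fh_x\otimes\fh_y\to\fk_z\otimes\fk_{z'}$ of $A^1$ satisfies
\[
\|\hat{\mathsf a}\Psi\|^2\le\eps_{xyzz'}\langle\Psi,(t+g_x+g_y)\Psi\rangle,
\]
where the numbers $\eps_{xyzz'}$ are negligible.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{e:lowlow}
t^{-1}\|A^{zz'}_{xy}\Pi\|^2\quad\text{is negligible.}
\end{equation}
For $a\neq b$, the decay of $\varphi$ and $w_L$ gives $\|w_L^{1/2}\varphi_a\otimes\varphi_b\|^2\le Ce^{-9\ell/5}$. By Proposition~\ref{p:one}(2) and the form bound on $w_L$, it follows that
\[
\|A(e_a\otimes e_b)\|=\|w_L^{1/2}\omega_a\otimes\omega_b\|\le C\beta .
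\]
As $\beta^2/t\to0$, this handles tuples of bounded diameter $\varrho_*$. For larger diameters, \eqref{e:hardy} and Lemma~\ref{l:blocks}(1) give $\|A^{zz'}_{xy}\Pi\|\le Ce^{-c\ell(\varrho_*-C)}$. This proves \eqref{e:lowlow}.

Let $N_x$ be the number of particles in the cell $x$. We claim next that
\begin{equation}\label{e:rough}
\|\hat{\mathsf a}\Psi\|^2\le\eps'_{xyzz'}\langle\Psi,(1+N_x+N_y)\Psi\rangle
\end{equation}
with negligible $\eps'_{xyzz'}$. There are three cases.
\begin{itemize}
\item Suppose that $(z,z')\ne(x,y)$, say $z\ne x$. Use \eqref{e:hardy}, and then \eqref{e:pauli} with $p=B_{zx}^*(1-\Delta)B_{zx}$ and $p'=B_{z'y}^*B_{z'y}$. Lemma~\ref{l:blocks}(1) gives the claim.
\item If $z=z'=x=y$, then $\mathsf a=A^{xx}_{xx}\Pi$, and \eqref{e:lowlow} applies.
\item If $z=x\ne y=z'$, then $\mathsf a$ is the sum of $A^{xy}_{xy}\Pi$ and two terms with one bound and one excited particle. By Proposition~\ref{p:one}(2),
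\[
\int w_L(u-u')|\omega_a(u)|^2\,du\le Ce^{-2\alpha|u'-a|}.
\]
For $a\in Q_x$ and $u'\in O_y$, this is at most $Ce^{-c\ell\varrho(x,y)}$. Apply \eqref{e:pauli}, with $p$ proportional to the projection onto $\ell^2(Q_x)$. The other term is symmetric to this one.
\end{itemize}

Finally, put $G=G_xG_y$. On $\Ran G$, only the part $\mathsf a\Pi=A^{zz'}_{xy}\Pi$ of $\mathsf a$ acts, and the two cells contain at most $2|Q|$ particles. So \eqref{e:lowlow} bounds $\|\hat{\mathsf a}G\Psi\|^2$ by a negligible multiple of $t\|\Psi\|^2$. For $(1-G)\Psi$ we use \eqref{e:rough}. Since $N_x\le2|Q|+\K_x$, Lemma~\ref{l:g} gives $(1+N_x+N_y)(1-G)\le C(g_x+g_y)$, which completes the proof.
\end{proof}

\subsection{The model operator and the proof of Theorem~\ref{m2}}
Take $\nu$ and $\gamma$ from Lemma~\ref{l:cell}, and put $\lambda=\gamma t$ and $\mu=-1+\nu t$. On $\F_\Lambda$ consider the form
\[
\widetilde H=\dG\bigl((U^*hU\oplus\tilde h)-\nu t\bigr)+\hat A^*\hat A .
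\]

We first relate $\widetilde H$ to \eqref{e:H}. The projection $JJ^*$ commutes with multiplication by functions on $\T_L$. By \eqref{e:B}, $A^*A$ therefore commutes with $\Theta\Theta^*$ in each variable, and its restriction to $\Ran\Theta\otimes\Ran\Theta$ is $w_L$.

It follows that $\widetilde H$ conserves the number $N'$ of particles in $(\Ran\Theta)^\perp$. Its restriction to $N'=0$ is unitarily equivalent, compatibly with the spin, to
\[
H^{\rm ph}=\bigoplus_N(H_{L,N}-\mu N).
\]
Drop the nonnegative interactions which involve a particle of $(\Ran\Theta)^\perp$, and use $\tilde h\ge c$. For large $\ell$ this gives $\widetilde H\ge H^{\rm ph}\otimes1+c_1N'$, with $c_1>0$ independent of $\ell$. Hence
\begin{equation}\label{e:phys}
\text{all eigenvectors of $\widetilde H$ with energy below $\inf\widetilde H+c_1$ have $N'=0$.}
\end{equation}

Next we put $\widetilde H$ into the setting of Theorem~\ref{t:abs}. Define $T_{xy}$ by \eqref{e:T}, and let
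\[
k_x=k_x^{\rm lat}G_x+\lambda^{-1}g_x,\qquad W_{xy}=\lambda^{-1}\bigl(\hat{\mathsf a}_{xy}^*\hat{\mathsf a}_{xy}+\hat{\mathsf a}_{yx}^*\hat{\mathsf a}_{yx}\bigr).
\]
We verify the four assumptions for large $\ell$.

Assumption (H1) follows from Lemmas~\ref{l:cell} and~\ref{l:g}, since $\lambda\to0$. The same lemmas give
\begin{equation}\label{e:k}
\K_x+1-G_x\le Cg_x\le C\lambda k_x .
\end{equation}

By \eqref{e:hardy} and Lemma~\ref{l:blocks}(1), $\lambda W_{xy}$ is at most $Ce^{-\dist(O_x,O_y)}\K_x$ times the number of excited particles in $y$. This gives the bound at fixed particle number required in (H2). By \eqref{e:k} it also gives $W_{xy}\le C\lambda e^{-\dist(O_x,O_y)}k_xk_y$. So (H2) holds.

The subspace $\Ran G_xG_y$ reduces $H^0_{\{x,y\}}$, and the restriction is $k^{\rm lat}_x+k_y^{\rm lat}$. The operator $T_{xy}$ changes $N_x$ and $N_y$ by one. Thus Lemma~\ref{l:exchange} gives (H3), with $M$ and $I_0$ depending only on $d$.

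For (H4), write
\[
\lambda^{-1}\widetilde H=\gamma^{-1}e|\Lambda|+H^0+\tau\sum_{x\sim y}T_{xy}+\Phi,
\]
with $e$ as in Lemma~\ref{l:cell}. We list the terms of $\Phi$ and check that their norms $|\cdot|$ are negligible.
\begin{itemize}
\item The errors in the matrix elements of $U^*hU$ are negligible by Proposition~\ref{p:one}(3).
\item The operators $\mathsf T-\nu N-e$ of the bound particles in a cell, and the hopping operators between cells, have been replaced by their compressions by $G=G_x$ or $G=G_xG_y$. For a bounded operator $F$, \eqref{e:k} gives $|F-GFG|\le C\lambda^{1/2}\|F\|$.
\item The term $-\nu t$ for the excited particles in a cell contributes $O(\lambda)$, by \eqref{e:k}.
\item The terms $\lambda^{-1}\dG(\tilde h_{xy}+\tilde h_{yx})$ with $x\ne y$ are negligible by Lemma~\ref{l:blocks}(2) and \eqref{e:k}.
\item The rest is $\lambda^{-1}\bigl(2\operatorname{Re}\langle\hat A^0\Psi,\hat A^1\Psi\rangle+\|\hat A^1\Psi\|^2\bigr)$. Expand it into pairs of blocks with a common target $\fk_z\otimes\fk_{z'}$. By definition, $\|\hat{\mathsf a}_{zz'}\Psi\|^2\le\lambda\|D_{\{z,z'\}}\Psi\|^2$. By Lemma~\ref{l:rest}, each block of $A^1$ satisfies $\|\hat{\mathsf a}\Psi\|^2\le C\eps_{xyzz'}\lambda\|D_{\{x,y\}}\Psi\|^2$. The Cauchy--Schwarz inequality shows that all these terms are negligible.
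\end{itemize}
Each term is indexed by at most six cells. If their diameter is $\varrho_*$, they lie in a connected set of at most $1+5\varrho_*$ cells. Hence $\|\Phi\|_1\to0$ as $\ell\to\infty$, uniformly in $L$, and (H4) holds for large $\ell$.

Given $\delta$, choose $s$ so large that $\tau\le\tau_0$, $C\tau^{1/2}\le\delta$ and $\tau^2I_0<\delta$, with the constants of Theorem~\ref{t:abs}. These do not depend on $\ell$. Then choose $\ell$ so large that (H1)--(H4) hold and $2\lambda<c_1$. Theorem~\ref{t:abs} gives, for all $L\ge3$,
\[
(1-\delta)\lambda(H^0+\tau^2I_0\He)\le\U^*\widetilde H\U-\inf\widetilde H\le(1+\delta)\lambda(H^0+\tau^2I_0\He).
\]

The operator $H^0+\tau^2I_0\He$ commutes with $P_\Lambda$. On $\Ran P_\Lambda$, where the particle number is $N_L$, it is $\tau^2I_0$ times the Heisenberg operator \eqref{e:heis}. On the orthogonal complement it is at least $1$. Since $\U$ preserves the particle number and the spin, we can apply the min--max principle in each sector. This gives the inequalities of Theorem~\ref{m2} for $\widetilde H$, with $I=\lambda\tau^2I_0$.

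The lower bounds pass to the restriction $H^{\rm ph}$. The upper bounds concern eigenvalues within $2\lambda$ of $\inf\widetilde H$, so they pass to $H^{\rm ph}$ by \eqref{e:phys}. In particular $\inf\widetilde H=\E-\mu N_L$. This proves Theorem~\ref{m2}, and with it Theorem~\ref{m1}. \qed

\end{document}
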